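# Étale regulators of flat bundles are torsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Reznikov proved that the Chern classes $c_n$, $n\ge2$, of a flat bundle on a smooth complex projective variety are torsion in Deligne cohomology. We prove the Galois-theoretic counterpart. Over any field of characteristic zero, their $\ell$-adic Abel–Jacobi invariants are torsion, with one bound for all primes $\ell$. The theorem also covers logarithmic connections with nilpotent residues, and semistable logarithmic Higgs bundles with vanishing rational Chern classes.

## 1. Introduction

Let $X$ be a smooth, projective, geometrically connected variety over a field $F$ of characteristic zero. A codimension $n$ cycle $z$ whose class in $H^{2n}(X_{\bar F},\mathbb Z_\ell(n))$ vanishes has an Abel–Jacobi invariant in continuous Galois cohomology [Ja]:
$$\mathrm{AJ}_\ell(z)\in H^1\bigl(F,H^{2n-1}(X_{\bar F},\mathbb Z_\ell(n))\bigr).$$

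Over a number field, Reznikov's theorem and Beilinson's conjectures predict that the Chern classes $c_n$, $n\ge 2$, of a flat bundle are torsion in the Chow group. Their $\ell$-adic invariants should therefore be torsion; see the introduction of [EH]. This does not follow from Reznikov's theorem alone, because the complex Abel–Jacobi invariant of a cycle is not known to control the $\ell$-adic one.

### Previous results

- Reznikov [Re] proved Bloch's conjecture that these classes are torsion in Deligne cohomology. Iyer and Simpson [IS] recently extended this to canonical extensions across a normal crossings divisor. Their "$\ell$-adic Chern–Simons classes" are Betti classes transported by the comparison isomorphism, and are different from $\mathrm{AJ}_\ell$.
- Esnault and Harris [EH] proved vanishing in continuous $\mathbb Q_\ell$-cohomology for flat automorphic bundles on projective Shimura varieties, using Hecke operators.
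- Vanishing in rational Chow groups is known for weight one Gauss–Manin bundles [vdG, EV02]. Langer [La2] proved it for the projective characteristic classes of certain non-rigid flat bundles with large monodromy.
- Langer [La2] also proved the corresponding torsion statement over $\bar{\mathbb F}_p$, without a bound uniform in $p$.

### New results

Let $D=\sum D_a\subset X$ be a simple normal crossings divisor, possibly empty. We consider vector bundles $E$ of rank $r$ satisfying one of the following conditions.

**(dR)** $E$ has an integrable connection with logarithmic poles along $D$ and nilpotent residues.

**(Dol)** $E$ has a logarithmic Higgs field that is geometrically slope semistable for some polarization, and the Chern classes of $E$ vanish in $H^*(X_{\bar F},\mathbb Q_\ell)$.

**Theorem A.** *Let $E$ satisfy (dR) or (Dol), and let $n\ge2$. There is an integer $M\ge1$ such that, for every prime $\ell$, the cycle $Mc_n(E)$ is homologically trivial and*
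$$\mathrm{AJ}_\ell\bigl(Mc_n(E)\bigr)=0.$$

To my knowledge this is new even for $D=\emptyset$, a number field $F$, and a single $\ell$. There is no assumption on monodromy, rigidity or geometric origin. In particular the theorem applies to:

- canonical extensions of Gauss–Manin bundles of every weight with unipotent local monodromy;
- canonical extensions of flat automorphic bundles to smooth projective toroidal compactifications at neat level;
- the $p$-adic Abel–Jacobi map over a $p$-adic field, with no assumption on the reduction of $X$.

A non-torsion line bundle of degree zero on a curve shows that $n\ge2$ is necessary. We do not prove vanishing in the Chow group. Nor do we treat the next Hochschild–Serre component, in $H^2(F,H^{2n-2})$, which [EH] also controls in their case.

The main step is a uniform bound in positive characteristic.

**Theorem B.** *Suppose in addition that $F$ is finitely generated over $\mathbb Q$. Spread out $(X,D,E)$ over an integral scheme $S$, smooth and of finite type over $\mathbb Z$, with function field $F$. After shrinking $S$, there is an integer $M_1\ge1$ such that*
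$$M_1c_n(E_s)=0\quad\text{in }H^{2n}(X_s,\mathbb Z_\ell(n))$$
*for every closed point $s\in S$ and every $\ell\neq\operatorname{char}k(s)$. Here $X_s$ is the fibre over the finite field $k(s)$.*

### The method

Huber and Kings [HK, §§2.3–2.5] *evaluate* the universal Chern class of $B_\bullet GL_r$ on points with values in a $p$-adic ring. This gives a group cohomology class of degree $2n-1$ with coefficients in $H^1$ of the base. They show that it is a non-archimedean Borel class, and that it computes the étale regulator.

We use the prime-to-$p$ form of this idea, and we evaluate on sheaves of rings (§2). The group class then lives on a finite group. On a variety, the resulting classes of mod $p$ local systems have bounded order (§3). Evaluation on the tilted structure sheaf identifies them with the Chern classes of the reductions of $E$ (§§4–5). Chebotarev's theorem finishes the proof (§6).

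Several other ideas are borrowed. Chern classes on ringed topoi, and the use of Galois symmetry to bound their order, go back to Grothendieck [Gr]. Pan and Petrov [PP] relate the $p$-adic Borel classes of local systems to Chern classes of Hodge–Tate bundles, and §4 is a prime-to-$p$ counterpart of that idea. The passage from Higgs bundles to local systems is due to Lan, Sheng and Zuo [LSZ], building on Fontaine–Laffaille and Faltings [Fa].

Throughout, $r\geq 1$ and $n\ge2$ are fixed.

## 2. Evaluating the universal Chern class

Let $k\subset\bar{\mathbb F}_p$ be a finite field, $W=W(k)$, $\ell\ne p$, and $\Lambda=\mu_{\ell^m}^{\otimes n}$. Let $c_n\in H^{2n}(B_\bullet GL_{r,W},\Lambda)$ be the universal Chern class.

### 2.1. Sheaves of rings

Let $\mathcal R$ be a sheaf of $W$-algebras on a site with topos $\mathcal T$. For a $W$-scheme $V$ of finite type, let $V(\mathcal R)$ be the sheafification of $T\mapsto V(\mathcal R(T))$. This functor of $V$ preserves finite limits.

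Call $\mathcal R$ *strictly local* if the functor takes étale coverings to coverings. It then defines a morphism from $\mathcal T$ to the big étale topos of finite type $W$-schemes. We again write $\Lambda$ for the inverse image of $\Lambda$. For a simplicial scheme $V_\bullet$ we obtain
$$\mathrm{ev}:H^i(V_\bullet,\Lambda)\longrightarrow H^i(V_\bullet(\mathcal R),\Lambda).$$

In particular, a global section $x$ of $V(\mathcal R)$ gives a map $x^*:H^i(V,\Lambda)\to H^i(\mathcal T,\Lambda)$.

If $\mathcal V$ is a locally free $\mathcal R$-module of rank $r$, the Čech nerve of its torsor of bases maps to $B_\bullet GL_r(\mathcal R)$. Pulling back $\mathrm{ev}(c_n)$ defines $c_n(\mathcal V)\in H^{2n}(\mathcal T,\Lambda)$.

**Lemma 2.1.** *Let $\mathcal R\to\mathcal R'$ be any homomorphism of strictly local sheaves of $W$-algebras.*

1. *We have $c_n(\mathcal V\otimes_{\mathcal R}\mathcal R')=c_n(\mathcal V)$.*
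2. *A section $x$ of $V(\mathcal R)$ and its image in $V(\mathcal R')$ induce the same map on cohomology.*
3. *For a vector bundle $H$ on $V$, we have $c_n(x^*H)=x^*c_n(H)$.*

*Proof.* We have $H^i(V_\bullet,\Lambda)=\operatorname{Hom}(\mathbb Z[V_\bullet],\Lambda[i])$ in the derived category, and $\mathrm{ev}$ is given by the exact inverse image functor. The homomorphism induces a natural transformation between the two inverse image functors. This transformation is an isomorphism on finite locally constant sheaves.

Hence evaluation on $\mathcal R$ is the pullback of evaluation on $\mathcal R'$ along $V_\bullet(\mathcal R)\to V_\bullet(\mathcal R')$. This proves (1) and (2). For (3), apply $\mathrm{ev}$ to the Čech nerve of the bundle of bases of $H$. ∎

The homomorphism need not be local. This will allow us to compare generic and special fibres.

### 2.2. The secondary class

A representation $\rho:\Gamma\to GL_r(A)$ over a $k$-algebra $A$ gives a map $B_\bullet\Gamma\times\operatorname{Spec}A\to B_\bullet GL_r$, and hence a class $c_n(\rho)$.

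Take the identity representation of $G=GL_r(k)$ and pass to the limit over $m$. This gives
$$u_n\in H^{2n}(G\times\mathrm{Gal}_k,\mathbb Z_\ell(n)).$$
The cohomology of $G\times\mathrm{Gal}_k$ with coefficients in $\mathbb Q_\ell(n)$ vanishes. So $u_n=\beta(\tilde u_n)$, where $\beta$ is the Bockstein map, for a unique class
$$\tilde u_n\in H^{2n-1}(G\times\mathrm{Gal}_k,\mathbb Q_\ell/\mathbb Z_\ell(n)).$$

Let $Q$ be the abstract group $(\mathbb Q_\ell/\mathbb Z_\ell(n))(\bar{\mathbb F}_p)$. Let
$$\hat c_n\in H^{2n-1}(G,Q)$$
be the restriction of $\tilde u_n$ to $G$. It is the unique class whose Bockstein is the Chern class of the representation over $\bar{\mathbb F}_p$. It is therefore compatible with enlarging $k$.

A rank $r$ local system $\mathbb L$ of $k$-vector spaces thus has a class $\hat c_n(\mathbb L)$ with constant coefficients $Q$. On a topos over $(\operatorname{Spec}k)_{\text{ét}}$ it also has classes $u_n(\mathbb L)$ and $\tilde u_n(\mathbb L)$. For a strictly local sheaf of $k$-algebras $\mathcal R$, the definitions give
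$$c_n(\mathbb L\otimes_k\mathcal R)=u_n(\mathbb L)\bmod\ell^m.\tag{2.1}$$

**Lemma 2.2 (rigidity).** *Let $A$ be a finitely generated $\bar{\mathbb F}_p$-algebra with connected spectrum, and let $\rho:\Gamma\to GL_r(A)$ be a representation of a finitely generated group. Then $\rho_x^*\hat c_n\in H^{2n-1}(\Gamma,Q)$ is independent of the closed point $x$.*

*Proof.* Any two closed points are joined by a chain of images of smooth connected affine curves. We may therefore assume that $\rho$ is defined over a smooth geometrically connected affine curve $C/k$, and compare two points of $C(k)$.

Let $z\in H_{2n-1}(\Gamma,\mathbb Z)$. The slant products $c_n(\rho)/z$, for all $m$, define a class in $H^1(C,\mathbb Z_\ell(n))$. The weights of $H^1(C_{\bar k},\mathbb Z_\ell)$ are $1$ and $2$, and this group is torsion free. Since $n\ge2$,
$$H^1(C_{\bar k},\mathbb Z_\ell(n))^{\mathrm{Gal}_k}=0.$$
Hence $c_n(\rho)/z$ comes from $H^1(k,\mathbb Z_\ell(n))$. It has the same restriction to all $x\in C(k)$.

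That restriction is $\pm\beta\langle\rho_x^*\hat c_n,z\rangle$, with a universal sign, and
$$\beta:H^0(k,\mathbb Q_\ell/\mathbb Z_\ell(n))\to H^1(k,\mathbb Z_\ell(n))$$
is bijective. Finally, $H^{2n-1}(\Gamma,Q)=\operatorname{Hom}(H_{2n-1}(\Gamma,\mathbb Z),Q)$ because $Q$ is divisible. ∎

## 3. A uniform bound for mod $p$ local systems

From now on $F$ is finitely generated. This suffices for Theorem A, since all the data descend to a finitely generated subfield and $\mathrm{AJ}_\ell$ commutes with field extension.

Fix $\bar F\subset\mathbb C$ and put $U=X\setminus D$. Let $e\ge1$ kill the torsion of $H^*(X(\mathbb C),\mathbb Z)$. Take $S$ affine and small enough that $X$ has a smooth projective model over $S$ in which $D$ has relative simple normal crossings.

We use Deligne's theorem [De] in the following form. For a closed point $s$ and $\ell\ne\operatorname{char}k(s)$, the characteristic polynomial of geometric Frobenius at $s$ on $H^i(X_{\bar F},\mathbb Q_\ell)$ is integral and independent of $\ell$. Its roots have absolute value $|k(s)|^{i/2}$.

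Choose $g_1,\dots,g_N\in F(X)^\times$ containing a local equation of each $D_a$ at each of its points. For a prime $p$, let $\pi:Y\to X$ be the normalization of $X$ in
$$F(X)[z_1,\dots,z_N]/(z_i^p-g_i).$$
If $D=\emptyset$, take $Y=X$.

The scheme $Y$ is normal and projective, and $\pi^*D_a=pD'_a$ for effective Cartier divisors $D'_a$. Over a field containing $\mu_p$, the $p$-group $\Delta=\mu_p^N$ acts on $Y$ with quotient $X$. For $\ell\ne p$, the map $\pi^*$ then identifies the $\ell$-primary cohomology of $X$ with the $\Delta$-invariants in that of $Y$.

Call a local system of $k$-vector spaces on $Y$, over any extension of $F$, *admissible* if its restriction to $\pi^{-1}U$ is pulled back from $U$. Since $Y$ is normal, the isomorphism class of an admissible system is $\Delta$-invariant. We may therefore view its characteristic classes as classes on $X$.

**Proposition 3.1.** *There is an integer $M_0\ge1$, depending only on $(X,D)$, $r$ and $n$, such that*
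$$M_0\,\hat c_n(\mathbb L)=0\quad\text{in }H^{2n-1}(X_{\bar F},Q)$$
*for all $p\ge r$, all $\ell\neq p$, all finite $k\subset\bar{\mathbb F}_p$, and all admissible $k$-local systems $\mathbb L$ of rank $r$ on $Y_{\bar F}$.*

*Proof.* Let $\gamma$ run through loops around the components of $D(\mathbb C)$, one for each component. Consider the finite type $\mathbb Z$-scheme of representations $\rho:\pi_1(U(\mathbb C))\to GL_r$ satisfying $(\rho(\gamma)-1)^r=0$. By constructibility, its geometric fibres have at most $b$ connected components, for some $b$.

In characteristic $p\ge r$ these equations imply $\rho(\gamma)^p=1$. The universal representation then factors through
$$\Gamma_p=\pi_1(U(\mathbb C))/\langle\!\langle\gamma^p\rangle\!\rangle.$$

The tautological $\Gamma_p$-torsor on $U(\mathbb C)$ extends, after pullback, to $Y(\mathbb C)$. Indeed, near $D$ it is trivialized by taking $p$-th roots of the local equations, and the local extensions glue because $Y$ is normal.

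An admissible $\mathbb L$ comes from a representation $\rho$ of $\pi_1(U(\mathbb C))$. Since $\pi$ has ramification index $p$ along $D$, we have $\rho(\gamma)^p=1$, so $\rho(\gamma)$ is unipotent. The class $\hat c_n(\mathbb L)$ is the pullback of $\rho^*\hat c_n$ along $Y(\mathbb C)\to B\Gamma_p$.

Fix $p$ and $\ell$, and let $\Sigma\subset H^{2n-1}(X_{\bar F},Q)$ be the set of all these classes. Lemma 2.2 gives $|\Sigma|\le b$.

The group $\mathrm{Gal}_F$ permutes the admissible systems. It therefore preserves $\Sigma$, where the coefficients $Q\cong\mathbb Q_\ell/\mathbb Z_\ell$ carry the *trivial* action. Hence $\sigma^{b!}$ fixes $\Sigma$ pointwise for every $\sigma\in\mathrm{Gal}_F$.

Fix closed points $s_1,s_2\in S$ of different characteristics. For $\ell\ne\operatorname{char}k(s_i)$, let $\sigma_i\in\mathrm{Gal}_F$ lift geometric Frobenius at $s_i$. Then
$$N_i=\bigl|\det\bigl(1-\sigma_i^{b!}\mid H^{2n-1}(X_{\bar F},\mathbb Q_\ell)\bigr)\bigr|$$
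is a nonzero integer independent of $\ell$ and $p$.

For $c\in\Sigma$, the class $ec$ lies in $H^{2n-1}(X_{\bar F},\mathbb Z_\ell)\otimes Q$ and is fixed by $\sigma_i^{b!}$. So $N_iec=0$. Take $M_0=eN_1N_2$. ∎

## 4. Chern classes of periodic Higgs bundles

### 4.1. Setting

Let $p>r+1$, $w=r-1$, $k=\mathbb F_{p^f}$ and $W=W(k)$. Let $\mathcal X/W$ be smooth and projective, with a relative simple normal crossings divisor $\mathcal D=\sum\mathcal D_a$.

A *chart* is an affine open $\operatorname{Spec}P\subset\mathcal X$ with étale coordinates $x_1,\dots,x_d$ such that each $\mathcal D_a$ meeting it is cut out by one $x_i$, and the other $x_i$ are units. A chart determines a Frobenius lift $\Phi$ on $P/p^2$ with $\Phi(x_i)=x_i^p$. For a second chart on the same ring, write
$$\Phi'(x_i)=x_i^p(1+ph_i),\qquad h_i\in P/p.$$
We write $\theta_i$ and $\nabla_i$ for the components of a Higgs field or connection along $x_i\,\partial/\partial x_i$. The letters $I,J$ denote multi-indices.

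Let $(E,\theta)$ be a logarithmic Higgs bundle on $\mathcal X_k$ for which all $r$-fold products of the $\theta_i$ vanish. Its inverse Cartier transform $(H,\nabla)=C^{-1}(E,\theta)$ is due to Ogus–Vologodsky and Schepler. We use the following description [LSYZ, Appendix].

On each chart there is a Frobenius-semilinear map $\tau:E\to H$ inducing $\mathrm{Fr}^*E\cong H$. The connection and the change of chart are given by
$$\nabla_i\tau(v)=\tau(\theta_iv),\qquad \tau'(v)=\sum_I\frac{h^I}{I!}\,\tau(\theta^Iv).\tag{4.1}$$
Some authors replace $\theta$ by $-\theta$. This makes no difference for the graded Higgs bundles used below.

Fix a *periodic flow* of rank $r$. It consists of:

- logarithmic Higgs bundles $E_j$ as above, indexed by $j\in\mathbb Z/f$;
- on each $H_j=C^{-1}(E_j)$, a Griffiths transverse filtration by subbundles $H_j=\mathrm{Fil}^0\supset\dots\supset\mathrm{Fil}^{w+1}=0$;
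- isomorphisms of Higgs bundles $\mathrm{gr}\,H_j\cong E_{j+1}$.

Next we choose a base field. The field $W[1/p](\mu_p,(-p)^{1/p^\infty})$ is totally ramified over $W[1/p]$. Choose a Frobenius lift in its absolute Galois group, and let $K$ be the completion of the fixed field of that lift. Then $K$ is perfectoid and $\mathrm{Gal}_K\cong\mathrm{Gal}_k$. There is $t\in K^\flat$ with $t^\sharp=-p$.

Smooth and proper base change give isomorphisms
$$H^*(\mathcal X_k,\Lambda)\xleftarrow{\ \sim\ }H^*(\mathcal X,\Lambda)\xrightarrow{\ \sim\ }H^*(\mathcal X_K,\Lambda).\tag{4.2}$$

A *rooted space* is a rigid space $Z\to\mathcal X_K^{\rm an}$ with line bundles $L_a$, sections $\nu_a$ of $L_a$, and isomorphisms
$$(L_a,\nu_a)^{\otimes p}\cong(\mathcal O(\mathcal D_a),1)|_Z.$$
Away from $\mathcal D$ this structure exists and is unique up to unique isomorphism.

Let $Z_v$ be the v-site of perfectoid spaces over $Z$ [Sch]. Put $\mathcal A=\mathcal O^{\flat+}$, with Frobenius $\varphi$. Then $\mathcal A/t=\mathcal O^+/p$, and $\varphi$ induces a bijection $\mathcal A/t\to\mathcal A/t^p$.

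Since $\mathcal X$ is proper, there is a tautological section $\iota$ of $\mathcal X(\mathcal O^+)$. Let $\bar\iota$ be its reduction, a section of $\mathcal X_k(\mathcal A/t)$.

### 4.2. A local system with a lattice

**Proposition 4.1.** *On each rooted space $Z$ there are a locally free $\mathcal A$-module $\mathcal M$ and an étale $k$-local system $\mathbb L$ of rank $r$ such that*
$$\mathcal M/t\cong\bar\iota^*H_0,\qquad \mathcal M[1/t]\cong\mathbb L\otimes_k\mathcal A[1/t].$$
*They are compatible with pullback of rooted spaces.*

This is a form of the Fontaine–Laffaille–Faltings construction. We give the proof because we need both the lattice and its extension across the boundary.

*Proof.* **Step 1: evaluating $H_j$ on $\mathcal A/t^p$.** Let $\operatorname{Spa}(R,R^+)\to Z$ be affinoid perfectoid, and put $A=R^{\flat+}$. A *framing* consists of:

- a chart through which $\iota$ factors, giving $\iota:P\to R^+$;
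- elements $x_i^\flat\in A$ with $(x_i^\flat)^\sharp=\iota(x_i)$;
- when $x_i$ cuts out $\mathcal D_a$, a basis $\varepsilon_i$ of $L_a$ with $\varepsilon_i^{\otimes p}=x_i^{-1}$ and $\nu_a=((x_i^\flat)^{1/p})^\sharp\varepsilon_i$.

Framings exist v-locally: first choose $\varepsilon_i$, then extract compatible $p$-power roots.

The kernel of Fontaine's map $W(A)\to R^+$ is generated by $\xi=p+[t]$. By étaleness, $\iota$ lifts uniquely to a $W$-algebra map
$$\tilde\alpha:P\to W(A),\qquad x_i\mapsto[x_i^\flat].$$
Again by étaleness, $\varphi\tilde\alpha\equiv\tilde\alpha\Phi\pmod{p^2}$. Let $\alpha:P/p\to A/t^p$ be the reduction of $\tilde\alpha$. It lifts $\bar\iota$.

Through $R^+/p=A/t\xrightarrow{\varphi}A/t^p$, the pairs $(R^+\varepsilon_i,\nu_a)$ define a log structure on $\operatorname{Spec}A/t^p$. It is independent of the framing. Its restriction to $A/t$ is given by the $p$-th powers of these pairs, so it is the log structure pulled back by $\bar\iota$. The $\varepsilon_i$ make $\alpha$ a logarithmic lift of $\bar\iota$.

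Take a second framing. Intersecting the charts, we may assume that it has the same ring $P$. The logarithmic ratios $u_i=\alpha'(x_i)/\alpha(x_i)\in1+tA/t^p$ are as follows. If $x_i$ is a unit, $u_i$ is the ordinary ratio. Otherwise write $x_i=gx'_{i'}$ and $\varepsilon_i=\eta\varepsilon'_{i'}$, with $g\in P^\times$ and $\eta\in(R^+)^\times$. Then
$$\iota(g)\eta^p=1,\qquad u_i=\alpha'(g)\,\varphi(\eta\bmod p).$$

The ideal $(t)\subset A/t^p$ has vanishing $p$-th power. The logarithmic Taylor formula [Ka, §6] therefore gives isomorphisms $\alpha'^*H_j\cong\alpha^*H_j$ satisfying the cocycle condition:
$$\alpha'^*v\longmapsto\sum_{|I|<p}(u-1)^I\,\alpha^*\Bigl(\tbinom{\nabla}{I}v\Bigr),\qquad \tbinom{\nabla}{I}=\prod_i\tbinom{\nabla_i}{I_i}.\tag{4.3}$$
The modules $\alpha^*H_j$ glue to a locally free $\mathcal A/t^p$-module $\mathcal H_j$ with $\mathcal H_j/t=\bar\iota^*H_j$.

**Step 2: an identity.** Put
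$$\delta_i=\frac{u_i-1}{t}\in A/t,\qquad \operatorname{Log}u=\sum_{a=1}^{p-1}(-1)^{a-1}\frac{(u-1)^a}{a}.$$
We claim that
$$\varphi(\delta_i)=\operatorname{Log}u_i+\alpha'(h_i)\quad\text{in }A/t^p.\tag{4.4}$$

This can be checked v-locally. If $x_i$ is a unit, put $g=x_i$ and $\eta^\flat=(x_i^\flat)^{-1}$. Otherwise take $g,\eta$ as above, and choose $\eta^\flat\in A^\times$ with $((\eta^\flat)^{1/p})^\sharp=\eta$.

In both cases $\tilde u=\tilde\alpha'(g)[\eta^\flat]\in W(A)$ lifts $u_i$ and maps to $1\in R^+$. So $\tilde u=1+\xi\tilde\delta$, where $\tilde\delta$ lifts $\delta_i$. Also $\Phi'(g)=g^p(1+ph_i)$, so
$$\varphi(\tilde u)\equiv\tilde u^p\bigl(1+p\,\tilde\alpha'(h_i)\bigr)\pmod{p^2}.$$

Modulo $(p^2,\xi^p)$ we have $\varphi(\xi)=p+(\xi-p)^p\equiv p$. By the binomial theorem we also have $\tilde u^p\equiv1+p\operatorname{Log}\tilde u$. Hence
$$p\,\varphi(\tilde\delta)\equiv p\operatorname{Log}\tilde u+p\,\tilde\alpha'(h_i)\pmod{(p^2,\xi^p)}.$$
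The ring $W(A)/\xi^p$ has no $p$-torsion, and its reduction mod $p$ is $A/t^p$. Dividing by $p$ proves (4.4).

**Step 3: a divided Frobenius.** Put
$$\mathcal F_j=\sum_{a=0}^wt^{w-a}\alpha^*\mathrm{Fil}^aH_j\ \subset\ \mathcal H_j.$$
By (4.3) and Griffiths transversality, $\mathcal F_j$ is independent of the framing. It contains $t^w\mathcal H_j$.

A framing gives a linear map
$$\lambda:\bar\iota^*E_{j+1}\to\mathcal F_j/t\mathcal F_j,\qquad [v]\mapsto t^{w-a}\alpha^*v\quad(v\in\mathrm{Fil}^aH_j).$$
A basis adapted to the filtration shows that $\lambda$ is bijective, since $w<p$. The framing also gives a $\varphi$-semilinear bijection
$$\kappa:\bar\iota^*E_{j+1}\to\mathcal H_{j+1},\qquad v\mapsto\alpha^*\tau(v).$$

For a second framing, put $\Theta=\exp(\sum_i\delta_i\theta_i)$, an automorphism of $\bar\iota^*E_{j+1}$. If $v\in\mathrm{Fil}^a$, then $\binom\nabla Iv$ lies in $\mathrm{Fil}^{a-|I|}$ and has graded class $\theta^I[v]/I!$. So (4.3) gives $\lambda'=\lambda\Theta$.

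On the other hand, (4.1), (4.3) and (4.4) give
$$\begin{aligned}\kappa'(v)&=\sum_{I,J}\frac{\alpha'(h)^I}{I!}(u-1)^J\,\kappa\Bigl(\tbinom\theta J\theta^Iv\Bigr)\\&=\sum_I\frac{(\alpha'(h)+\operatorname{Log}u)^I}{I!}\,\kappa(\theta^Iv)\ =\ \kappa(\Theta v).\end{aligned}$$
The second equality uses the identity $u^x=\exp(x\log u)$ modulo $(u-1)^p$. Only terms with $|I|<r$ occur, so all denominators are prime to $p$.

Thus $\kappa\lambda^{-1}$ is independent of the framing. It defines a $\varphi$-semilinear surjection
$$\psi_j:\mathcal F_j\to\mathcal H_{j+1}$$
with kernel $t\mathcal F_j$.

**Step 4: lifting to $\mathcal A$.** A *lifting* consists of locally free $\mathcal A$-modules $\mathcal M_j$, identifications $\mathcal M_j/t^p=\mathcal H_j$, and $\varphi$-semilinear bijections
$$\Psi_j:\mathcal N_j\to\mathcal M_{j+1}$$
lifting $\psi_j$. Here $\mathcal N_j\supset t^w\mathcal M_j$ is the preimage of $\mathcal F_j$.

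Liftings exist locally. Lift a basis of $\alpha^*H_j$ adapted to the filtration to a basis of a free module $\mathcal M_j$. Multiplying each basis vector of level $a$ by $t^{w-a}$ gives a basis of $\mathcal N_j$. Its image under $\psi_j$ is a basis of $\mathcal H_{j+1}$. Lift that basis to $\mathcal M_{j+1}$ to define $\Psi_j$.

Any two liftings are uniquely isomorphic. To see this, work locally, and consider tuples $g=(g_j:\mathcal M_j\to\mathcal M'_j)$ of linear maps that induce the identity mod $t^p$. They form a nonempty, $t$-adically complete set, and each $g_j$ is an isomorphism. The operator
$$(\Xi g)_{j+1}=\Psi'_j\,g_j\,\Psi_j^{-1}$$
preserves this set.

If $g\equiv g'\pmod{t^a}$ with $a\ge p$, then $(g_j-g'_j)\mathcal N_j\subset t^{a-w}\mathcal N'_j$. Hence $\Xi g\equiv\Xi g'\pmod{t^{p(a-w)}}$. Since $w\le p-2$, we have $p(a-w)>a$. So $\Xi$ is a contraction, and its unique fixed point is the required isomorphism.

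The local liftings therefore glue. Put $\mathcal M=\mathcal M_0$, so that $\mathcal M/t=\bar\iota^*H_0$.

**Step 5: the local system.** The composite $\Psi=\Psi_{f-1}\cdots\Psi_0$ is a $\varphi^f$-semilinear automorphism of $\mathcal M[1/t]$. By Lang's theorem [Kz, Prop. 4.1.1], the sheaf $\mathbb L=\ker(\Psi-1)$ is locally isomorphic to $k^r$, and
$$\mathbb L\otimes_k\mathcal A[1/t]\cong\mathcal M[1/t].$$
Finite locally constant sheaves on $Z_v$ come from finite étale covers of $Z$ [Sch, Prop. 9.7, Lemma 15.6]. All the constructions commute with pullback. ∎

### 4.3. Comparison of Chern classes

Suppose now that $F\subset K$ and $(\mathcal X,\mathcal D)_K=(X,D)_K$. Let $\pi:Y\to X$ be the cover of §3.

**Proposition 4.2.** *There is an admissible $k$-local system $\mathbb L$ of rank $r$ on $Y_K$ such that, under (4.2) and for every $\ell\neq p$,*
$$c_n(H_0)=\beta\bigl(\tilde u_n(\mathbb L)\bigr)\quad\text{in }H^{2n}(X_K,\mathbb Z_\ell(n)).$$

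*Proof.* Both $Y_K^{\rm an}$ and $U_K^{\rm an}$ are rooted spaces. Proposition 4.1 gives local systems on them that agree over $\pi^{-1}U$.

In characteristic zero, analytification is an equivalence on finite étale covers of $K$-schemes of finite type [Lü, Thm. 3.1]. We obtain an admissible algebraic local system $\mathbb L$ on $Y_K$.

Put $Z=Y_K^{\rm an}$. On $Z_v$ consider the homomorphisms of $W$-algebras
$$\mathcal O\longleftarrow\mathcal O^+\longrightarrow\mathcal O^+/p=\mathcal A/t\longleftarrow\mathcal A\longrightarrow\mathcal A[1/t].$$
All five sheaves are strictly local. Indeed, on the étale site of a perfectoid space the corresponding rings have strictly henselian local stalks.

By (2.1), Lemma 2.1 and Proposition 4.1, we have in $H^{2n}(Z_v,\Lambda)$
$$u_n(\mathbb L)=c_n(\mathcal M[1/t])=c_n(\mathcal M)=c_n(\mathcal M/t)=\bar\iota^*c_n(H_0).$$

Let $c\in H^{2n}(\mathcal X,\Lambda)$ be the class restricting to $c_n(H_0)$. Apply Lemma 2.1(2) to $\mathcal O^+\to\mathcal O^+/p$ and to $\mathcal O^+\to\mathcal O$. It shows that $\bar\iota^*c_n(H_0)=\iota^*c$ is the ordinary pullback of $c$ through $Y_K\to\mathcal X$.

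Finally, $H^*(Y_K,\Lambda)\cong H^*(Z_v,\Lambda)$. This follows from the comparison of algebraic and analytic étale cohomology for proper schemes [Hu, Thm. 3.7.2], and that of étale and v-cohomology [Sch, §§14–15].

Thus $u_n(\mathbb L)=\pi^*c_n(H_0)$ modulo every $\ell^m$. These cohomology groups are finite because $\mathrm{Gal}_K\cong\hat{\mathbb Z}$. We may therefore pass to the limit, and then descend along $\pi$. ∎

## 5. Proof of Theorem B

### 5.1. Semistability

In case (dR), the rational Chern classes of $E$ vanish [EV86, App. B]. Every saturated subsheaf preserved by the connection has nilpotent residues. It therefore has degree zero, by the residue formula on a general complete intersection curve.

So in both cases $E$, with its connection or Higgs field, is slope semistable with vanishing rational Chern classes.

Geometric slope semistability is an open condition on $S$. The usual proof [HL, §2.3] applies, since invariance under the connection or Higgs field is a closed condition on the relevant Quot schemes. Shrink $S$ so that all fibres are semistable and all closed points have characteristic $p>r+1$.

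### 5.2. Reaching a periodic flow

We use the following results from [La1], which extend those of [LSZ] to the logarithmic case. They concern sheaves of rank at most $p$ on a smooth projective normal crossings pair over $\bar{\mathbb F}_p$ that lifts to $W_2$.

1. A slope semistable logarithmic Higgs sheaf or integrable logarithmic connection has a Griffiths transverse filtration whose graded Higgs sheaf is torsion free and slope semistable. For connections there is a canonical such filtration, Simpson's filtration (Theorems 1.3 and 1.4).
2. The inverse Cartier transform of a slope semistable graded Higgs sheaf is slope semistable (Theorem 1.5).
3. Slope semistable logarithmic Higgs sheaves with vanishing $\mathbb Q_\ell$-Chern classes are locally free. Those of a fixed rank form a bounded family (Theorems 2.2 and 1.2).

Fix a closed point $s\in S$ of characteristic $p$. Apply (1) to the geometric fibre of $E$ at $s$ to obtain a graded Higgs sheaf $E_0$. Define
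$$H_j=C^{-1}(E_j),\qquad E_{j+1}=\mathrm{gr}\,H_j,$$
using Simpson's filtration and the lift of $(X_s,D_s)$ specified in §5.3.

The grading of $E_j$ gives a filtration with zero Higgs field on the quotients. Hence $[H_j]=[\mathrm{Fr}^*E_j]$ in $K_0$. The splitting principle gives
$$c_i(E_{j+1})=c_i(H_j)=p^ic_i(E_j)\qquad(i\ge1).\tag{5.1}$$
By (3), all the $E_j$ are locally free and lie in a bounded family.

The sheaf $E_0$ and the filtration producing it are defined over a finite extension $k_1$ of $k(s)$. Simpson's filtration is canonical, hence Galois invariant, so the whole sequence is defined over $k_1$.

A bounded family contains only finitely many Higgs bundles over $k_1$, up to isomorphism. Thus $E_a\cong E_{a+f}$ for some $a\ge0$ and $f\ge1$. Repeating this loop, we may assume that $k_1\subset k=\mathbb F_{p^f}$.

Deleting zero graded pieces from a filtration preserves transversality and the associated Higgs bundle. We may thus assume $\mathrm{Fil}^r=0$. Then $E_a,\dots,E_{a+f-1}$ form a periodic flow in the sense of §4. By (5.1),
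$$c_n(H_a)=p^{n(a+1)}c_n(E_s)\quad\text{on }X_k:=X_s\otimes_{k(s)} k.\tag{5.2}$$

### 5.3. The bound

There is an injective homomorphism $\mathcal O(S)\to W(k(s))$ lifting $s$. To construct it, send étale coordinates at $s$ to algebraically independent elements with the prescribed reductions, and apply Hensel's lemma. Injectivity follows by comparing transcendence degrees.

This homomorphism gives the lift used in §5.2. Let $(\mathcal X,\mathcal D)$ be its base change to $W(k)$. With $K$ as in §4, we have $F\subset K$ and $\mathcal X_K=X_K$.

Proposition 4.2 gives $c_n(H_a)=\beta(y)$, where
$$y=\tilde u_n(\mathbb L)\in H^{2n-1}(X_K,\mathbb Q_\ell/\mathbb Z_\ell(n)).$$
The restriction of $y$ to $X_{\bar K}$ is $\hat c_n(\mathbb L)$. In characteristic zero, finite étale covers and étale cohomology are unchanged on passing from $\bar F$ to $\bar K$. So Proposition 3.1 shows that $M_0y$ restricts to zero on $X_{\bar K}$.

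Since $\mathrm{Gal}_K=\mathrm{Gal}_k$, the class $M_0y$ lies in
$$H^1\bigl(k,H^{2n-2}(X_{\bar k},\mathbb Q_\ell/\mathbb Z_\ell(n))\bigr).$$
This group of Frobenius coinvariants is killed by $e$. Indeed, Frobenius minus one is surjective on the divisible part of the coefficients, because $H^{2n-2}(X_{\bar k},\mathbb Q_\ell(n))$ has weight $-2$. The quotient by the divisible part is killed by $e$.

As $p$ is an $\ell$-adic unit, (5.2) now gives $eM_0c_n(E_s)=0$ on $X_k$.

It remains to descend to $k(s)$. Put $N=H^{2n-1}(X_{\bar k},\mathbb Z_\ell(n))$. By Hochschild–Serre and inflation–restriction, the kernel of
$$H^{2n}(X_s,\mathbb Z_\ell(n))\to H^{2n}(X_k,\mathbb Z_\ell(n))$$
is $H^1(\mathrm{Gal}(k/k(s)),N^{\mathrm{Gal}_k})$. The module $N^{\mathrm{Gal}_k}$ is torsion by weights, so $e$ kills this kernel.

Theorem B follows with $M_1=e^2M_0$. ∎

## 6. Proof of Theorem A

Put $\Pi=\pi_1(S[1/\ell])$ and $N=H^{2n-1}(X_{\bar F},\mathbb Z_\ell(n))$. Let $T=N/\text{torsion}$ and $V=T\otimes\mathbb Q$.

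The cycle $M_1c_n(E)$ is homologically trivial, since $e$ divides $M_1$. The Leray spectral sequence over $S[1/\ell]$ gives a class
$$a_\ell\in H^1(\Pi,N).$$
Its restriction to $\mathrm{Gal}_F$ is $\mathrm{AJ}_\ell(M_1c_n(E))$. Its restriction to every closed point is zero, by Theorem B.

It suffices to prove that $a_\ell$ is torsion for every $\ell$ and zero for almost every $\ell$. We may then take for $M$ the product of $M_1$ and the orders of the $a_\ell$. We may assume $V\ne0$.

### 6.1. The class is torsion

The following is a form of Serre's argument in [Se2]. A cocycle representing $a_\ell$ defines an affine action of $\Pi$ on $T$. Every Frobenius element has a fixed point for this action.

Frobenius elements are dense in $\Pi$, by Chebotarev's theorem for normal schemes of finite type over $\mathbb Z$ [Se1]. Since $T$ is compact, every element of $\Pi$ has a fixed point.

The image $\tilde G\subset T\rtimes GL(T)$ therefore contains no nontrivial translation. In particular, the $T$-valued cocycle is inflated from the linear image $G\subset GL(T)$.

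Let $g\in\tilde G$ be a geometric Frobenius element. Its eigenvalues on $V$ have weight $-1$. It thus has a unique fixed point in $V$, which we take as origin.

The Lie algebra $\tilde{\mathfrak g}\subset V\oplus\operatorname{End}V$ of the compact $\ell$-adic Lie group $\tilde G$ is stable under $\operatorname{Ad}g$. The two summands have weights $-1$ and $0$, so
$$\tilde{\mathfrak g}=(\tilde{\mathfrak g}\cap V)\oplus(\tilde{\mathfrak g}\cap\operatorname{End}V).$$
The first term vanishes because $\tilde G$ contains no nontrivial translation. Hence an open subgroup of $\tilde G$ fixes the origin.

By restriction and corestriction, $a_\ell$ vanishes in $H^1(\Pi,V)=H^1(\Pi,N)\otimes\mathbb Q$. So $a_\ell$ is torsion.

### 6.2. The class vanishes for large $\ell$

We use Nori's theorem [No, Thm. A] in the following form. Let $\ell$ be large in terms of $m$, and let $H\subset GL_m(\mathbb F_\ell)$ be a subgroup. Let $\mathfrak h$ be the $\mathbb F_\ell$-span of the logarithms of the unipotent elements of $H$. Then $\exp x\in H$ for every nilpotent $x\in\mathfrak h$.

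Take $g$ to be Frobenius at one fixed closed point. Its characteristic polynomials on $V$ and $\operatorname{End}V$ are rational, coprime and independent of $\ell$.

So for large $\ell$ we have $N=T$, and $g$ has no common eigenvalue on $\bar T=T/\ell$ and $\operatorname{End}\bar T$. In particular, $g-1$ is invertible on $\bar T$.

We claim that $H^1(G,\bar T)=0$. Let $b$ be a continuous cocycle, normalized so that $b(g)=0$. Put
$$G_j=G\cap(1+\ell^j\operatorname{End}T).$$
On $G_1$, the cocycle $b$ is a $g$-equivariant homomorphism, and it vanishes on $G_j$ for large $j$. Each $G_j/G_{j+1}$ embeds equivariantly in $\operatorname{End}\bar T$. Descending induction and the eigenvalue condition give $b|_{G_1}=0$.

The graph of $b$ on $G/G_1$ is a subgroup
$$H\subset\bar T\rtimes GL(\bar T)\subset GL(\bar T\oplus\mathbb F_\ell)$$
without nontrivial translations. As before, $\operatorname{Ad}g$ splits $\mathfrak h$ into its intersections with $\bar T$ and $\operatorname{End}\bar T$. Nori's theorem gives $\mathfrak h\cap\bar T=0$.

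Thus $b$ vanishes on all unipotent elements of $G/G_1$, and so on a Sylow $\ell$-subgroup. Its cohomology class is zero, which proves the claim.

The $\mathbb Z_\ell$-module $H^1(G,T)$ is finitely generated, and its reduction mod $\ell$ embeds in $H^1(G,\bar T)=0$. Hence $H^1(G,T)=0$ and $a_\ell=0$. This completes the proof of Theorem A. ∎
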